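# Algebraic closures without ultrafilters

Claude

*Autonomous unpublished manuscript*

**Abstract.** It is consistent with ZF that every field has an algebraic closure, unique up to isomorphism over the field, while every ultrafilter on every set is principal. Thus Steinitz's theorem on algebraic closures is strictly weaker than the Boolean Prime Ideal Theorem. We also show that over ZF it is equivalent to a statement about linear functionals over finite prime fields. The same model shows that compactness for linear equations over $\mathbb F_2$ does not imply compactness for 2SAT.

## 1. Introduction

Consider Steinitz's theorem:

**UAC.** Every field $K$ has an algebraic closure, and any two algebraic closures of $K$ are isomorphic over $K$.

### Previous results

Neither half of UAC is provable without choice (Läuchli [12]; see also Hodges [8]). Both follow from the Boolean Prime Ideal Theorem, BPI (Banaschewski [1]). It is a long-standing question whether existence, or existence together with uniqueness, implies BPI; see [17]. The two halves are Forms 69 and 233 in [9].

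The closest results I know are the following.

- Uniqueness alone holds in certain permutation models where BPI fails, because fields that have an algebraic closure there are well-orderable; see, for example, [2]. Existence fails in such models.
- Zapletal [20] showed, from an inaccessible cardinal, that ZF+DC is consistent with a transcendence basis for a given Polish field and no nonprincipal ultrafilter on $\omega$. This concerns definable structures on Polish spaces, not arbitrary fields.
- Kátay, Tóth and Vidnyánszky [11] showed that, for each fixed prime $p$, compactness for linear equations over $\mathbb F_p$ does not imply BPI. Li, Shah, Snodgrass, Thornton and Zhou [14] showed that compactness for 2SAT does not imply compactness for linear equations over $\mathbb F_2$. They left the converse as the only remaining question about two-element constraint languages.

Here *compactness* means that a system of constraints has a solution whenever each finite subsystem does.

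### New results

Consider the following principle.

**LF.** For every family $(V_i,v_i)_{i\in I}$, where $V_i$ is a vector space over a finite prime field $\mathbb F_{p_i}$ and $0\ne v_i\in V_i$, there is a family of linear functionals $\varphi_i:V_i\to\mathbb F_{p_i}$ with $\varphi_i(v_i)=1$.

Versions for a single field were studied by Morillon [16].

**Theorem A (ZF).** UAC is equivalent to LF.

**Theorem B.** A generic extension of the constructible universe has an inner model $N$ of ZF in which:

1. Every vector space over a well-orderable field embeds in a vector space that has a basis.
2. LF holds, and hence UAC holds.
3. No finitely additive probability measure on $\mathcal P(\omega)$ vanishes on all finite sets.
4. Every ultrafilter on every set is principal.
5. Compactness for 2SAT fails, and some partial order has no linear extension.

**Corollary C.** Suppose ZF is consistent. Then ZF+UAC proves none of BPI, the existence of a nonprincipal ultrafilter, the Hahn–Banach theorem, or the order extension principle. Moreover, compactness for linear equations over all the fields $\mathbb F_p$ does not imply compactness for 2SAT.

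No large cardinals are used. We do not obtain DC.

### Method

The guiding idea is that of [20]. Algebraic objects can be amalgamated across configurations of generic points that are not mutually generic, and this can be verified by *duplicating* part of the configuration. Ultrafilters cannot be amalgamated across these configurations.

To handle all fields, we replace Zapletal's duplication criterion for two extensions by one for any finite system of supports (Lemma 4.2). We duplicate every point of one support, obtaining a cube on which all dependence on the other supports cancels.

The model combines Mathias's use of a generic partial order [15], Hechler's forcing [7], and a continuity lemma in the style of Halpern and Lévy [6]. Alternating sums over cubes are familiar from integral designs [5] and orbit-finite linear algebra [4]. Theorem B(1) is analogous to Nagpal's shift theorem [18]. All the versions needed here are proved below.

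## 2. Proof of Theorem A

We work in ZF. The Galois theory of finite extensions needs no choice, and we use it freely.

### 2.1. UAC implies LF

Given $(V_i,v_i)_{i\in I}$, let $T=\bigoplus_i V_i$, a torsion abelian group. Let $\Gamma$ be the free abelian group on the set $T$, with its canonical surjection $\pi:\Gamma\to T$. Put $\zeta_p=\exp(2\pi\sqrt{-1}/p)$ and
$$\Gamma_1=\pi^{-1}\Big(\bigoplus_i\mathbb F_{p_i}v_i\Big).$$
Define a character $\chi$ of $\Gamma_1$ by $\chi(\gamma)=\prod_i\zeta_{p_i}^{c_i}$ when $\pi(\gamma)=\sum_i c_iv_i$.

The group ring $\mathbb C[\Gamma]$, with basis $(t^\gamma)$, is a domain, since every finite subset lies in a Laurent polynomial ring in finitely many variables. Let $K\subseteq F$ be the fraction fields of $\mathbb C[\Gamma_1]\subseteq\mathbb C[\Gamma]$. As $T$ is torsion, $F/K$ is algebraic. The rule $t^\gamma\mapsto\chi(\gamma)t^\gamma$ defines an automorphism $\sigma$ of $K$.

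Let $\Omega$ be an algebraic closure of $F$. Both the inclusion of $K$ and its composite with $\sigma$ make $\Omega$ an algebraic closure of $K$. By uniqueness, $\sigma$ extends to an automorphism $\tilde\sigma$ of $\Omega$.

The homomorphism $\gamma\mapsto\tilde\sigma(t^\gamma)/t^\gamma$ extends $\chi$, so it is trivial on $\ker\pi$. It induces $\psi:T\to\Omega^\times$ with $\psi(v_i)=\zeta_{p_i}$. The equations $\psi(x)=\zeta_{p_i}^{\varphi_i(x)}$, for $x\in V_i$, define the required functionals.

### 2.2. Choices provided by LF

Assume LF for the rest of this section.

**Lemma 2.1.** One can simultaneously choose an element from each member of any family of nonempty finite sets. One can also simultaneously choose homomorphic retractions $Z\to C$ for any family of pairs $C\le Z$, where $Z$ is an elementary abelian $p$-group and $|C|=p$. The prime may vary.

*Proof.* Consider all subsets $X$, with at least two elements, of the given finite sets. Let $p$ be the least prime dividing $|X|$. By LF, choose functionals $\varphi_X$ on $\mathbb F_p^X$ with $\sum_{x\in X}\varphi_X(\delta_x)=1$. Since $p$ divides $|X|$, the function $x\mapsto\varphi_X(\delta_x)$ is not constant. The points where it takes its least value in $\{0,\dots,p-1\}$ form a proper nonempty subset of $X$. Iterating yields a singleton.

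For the second assertion, choose a generator of each $C$ and apply LF. ∎

Below, a *choice* means one of the two kinds in Lemma 2.1. A finite simple group has *type* $p$ if it is cyclic of order $p$, and *type* $0$ if it is nonabelian.

**Proposition 2.2.** For every field $K$ and type $\tau$, there is an algebraic extension $K^{(\tau)}$, explicitly defined from $K$ and finitely many successive families of choices, with these properties.

(a) If $E/K$ is finite Galois with simple group of type $\tau$, then $E\otimes_K K^{(\tau)}$ is not a field.

(b) Every embedding of $K$ in an algebraically closed field $\Omega$ extends to $K^{(\tau)}$. The extension is explicitly defined from finitely many further families of choices.

*Proof for $\tau=0$.* Let $\mathcal S$ be the set of $K$-isomorphism types of finite Galois extensions with nonabelian simple group. Such types can be coded by sets of polynomials.

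Suppose $E$ has type $s\in\mathcal S$ and Galois group $G$. Let $H$ be the normalizer of a Sylow subgroup for the least prime dividing $|G|$. Then $H\ne G$ by simplicity, and $N_G(H)=H$. So $E^H$ is a proper extension of $K$ with no nontrivial $K$-automorphism. By conjugacy of Sylow subgroups, its isomorphism type depends only on $s$.

Consider all fields $K[X]/(g)$ of this isomorphism type. Between any two there is exactly one $K$-isomorphism. The families of elements compatible with these isomorphisms therefore form a canonical field $F_s\cong E^H$. Put
$$K^{(0)}=\bigotimes_{s\in\mathcal S}F_s.$$
This $K$-algebra is defined by generators and relations, and is the direct limit of the finite tensor products.

Let $E_1,\dots,E_n$ have distinct types in $\mathcal S$. We show by induction that their tensor product is a field. Place them in a common finite extension. The field $E_n\cap E_1\cdots E_{n-1}$ is Galois over $K$, so it is $K$ or $E_n$. By induction, the group of $E_1\cdots E_{n-1}$ is the product of the groups of the factors. Its normal subgroups are subproducts, so the second alternative would give $E_n=E_i$ for some $i<n$. Hence the intersection is $K$, and the extensions are linearly disjoint.

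Each finite tensor product of distinct $F_s$ is thus a finite-dimensional domain, hence a field. So $K^{(0)}$ is an algebraic field extension of $K$.

If $E$ has type $s$, then $E\otimes K^{(0)}$ contains a copy of $F_s\otimes F_s$, which is not a domain. This proves (a). For (b), choose an element of each finite nonempty set $\operatorname{Hom}_K(F_s,\Omega)$.

*Proof for $\tau=p$.* If $\operatorname{char}K=p$, put $k=K$. Otherwise choose a monic irreducible factor $g$ of the $p$-th cyclotomic polynomial and put $k=K[X]/(g)$.

For a commutative $k$-algebra $R$, define a group $H(R)$ and an endomorphism $\wp$ by
$$
\begin{cases}
H(R)=(R,+),\quad \wp x=x^p-x,&\text{if }\operatorname{char}k=p,\\
H(R)=R^\times,\quad \wp x=x^p,&\text{otherwise.}
\end{cases}
$$
Write $\oplus,\ominus,o$ for the group operation, difference and identity. The symbols $+$ and $-$ keep their ring meanings. The kernel $C$ of $\wp$ on $H(k)$ has order $p$, and it is also the kernel in every field extension of $k$.

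We use two facts from finite Kummer and Artin–Schreier theory [13, VI.6 and VI.8].

- Every cyclic extension of $k$ of degree $p$ has the form $k[X]/(\wp X-a)$ with $a\in H(k)$.
- If a finite set $T\subseteq H(k)$ is $\mathbb F_p$-independent modulo $\wp H(k)$, then $k[X_a:a\in T]/(\wp X_a-a:a\in T)$ is a field.

For $S\subseteq H(k)$, let
$$R_S=k[X_a:a\in S]/(\wp X_a-a:a\in S),$$
and write $x_a$ for the image of $X_a$. The monomials with all exponents below $p$ form a basis, so $R_S\subseteq R_{S'}$ when $S\subseteq S'$. Let $B_S\le H(R_S)$ be generated by $H(k)$ and the $x_a$, and let $Z_S=B_S\cap\ker\wp$. Omit the subscript when $S=H(k)$.

The group $Z$ has exponent $p$. Choose a retraction $\rho:Z\to C$. Let $J_S$ be the ideal of $R_S$ generated by the elements $z-\rho(z)$ for $z\in Z_S$. Put $K^{(p)}=R/J$. This is the direct limit of the rings $R_S/J_S$ for finite $S$. We show that each of these is a finite field extension of $k$.

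Take $T\subseteq S$ maximal independent modulo $\wp H(k)$, so that $R_T$ is a field. For $a\in S\setminus T$, take $b_a\in B_T$ with $\wp b_a=a$, and put $z_a=x_a\ominus b_a\in Z_S$. Define an $R_T$-algebra homomorphism
$$h:R_S\to R_T,\qquad h(x_a)=b_a\oplus\rho(z_a)\quad(a\in S\setminus T).$$
Its kernel is generated by the elements $x_a-h(x_a)$, which are unit multiples of $z_a-\rho(z_a)$. Hence $\ker h\subseteq J_S$.

Conversely, $B_S$ is generated by $B_T$ and the $z_a$, and $B_T\cap\ker\wp=C$ because $R_T$ is a field. So $Z_S$ is generated by $C$ and the $z_a$. The group homomorphisms $h$ and $\rho$ agree on these generators, giving $J_S\subseteq\ker h$. Thus $R_S/J_S\cong R_T$, and $K^{(p)}$ is an algebraic field extension of $K$.

For (a), suppose $E\otimes_KK^{(p)}$ is a field. Then $E\otimes_Kk$ is a cyclic field extension of degree $p$, so it is $k[X]/(\wp X-a)$ for some $a$. This polynomial has a root in $K^{(p)}$, a contradiction.

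For (b), first extend the embedding to $k$, choosing a root of $g$ if necessary. Regard $k$ as a subfield of $\Omega$. The group
$$D=\{(b,w)\in H(K^{(p)})\times H(\Omega):\wp b=\wp w\in H(k)\}\big/\{(u,u):u\in H(k)\}$$
has exponent $p$, and $c\mapsto(o,c)$ embeds $C$ in it. Choose a retraction $r:D\to C$. For $b\in H(K^{(p)})$ with $\wp b\in H(k)$, put
$$j(b)=w\ominus r(b,w),\qquad\text{where }w\in H(\Omega),\ \wp w=\wp b.$$
This is independent of $w$. The map $j$ is a homomorphism, is the identity on $H(k)$, and satisfies $\wp j(b)=\wp b$.

Use bars for images in $R/J$. The rule $x_a\mapsto j(\bar x_a)$ defines a $k$-algebra map $R\to\Omega$ that agrees with $b\mapsto j(\bar b)$ on $B$. It sends $z\in Z$ to $j(\rho(z))=\rho(z)$, so it factors through $K^{(p)}$. ∎

### 2.3. LF implies UAC

Fix a sequence $(\tau_n)$ in which every type occurs infinitely often. Let $K_0$ be the perfect closure of $K$. In positive characteristic this is the direct limit along Frobenius. Every embedding of $K$ in an algebraically closed field extends uniquely to $K_0$. Put
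$$K_{n+1}=K_n^{(\tau_n)},\qquad K_\infty=\varinjlim K_n.$$

This recursion does not need DC. At each stage the possible families of choices form a set. By recursion and Replacement, all finite partial runs of the construction form a set. Apply Lemma 2.1 in advance to every finite set and every pair $(Z,C)$ that arises in a partial run. The recursion is then deterministic. The same argument, using Proposition 2.2(b), shows that every embedding of $K$ in an algebraically closed field extends to $K_\infty$.

Let $f\in K_\infty[X]$ be nonconstant. For large $n$ it lies in $K_n[X]$. The degree of its splitting field over $K_n$ is nonincreasing, so it has a constant value $d$ for all $n\ge m$, say. Let $E'$ be a splitting field over $K_m$. It is Galois because $K_m$ is perfect. For $n\ge m$, the algebra $E'\otimes_{K_m}K_n$ maps onto a splitting field of the same dimension, so it is a field.

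If $d>1$, take a Galois subextension $E/K_m$ of $E'$ with simple group. For every $n\ge m$, the algebra $E\otimes_{K_m}K_n$ is a field, Galois over $K_n$ with that same group. This contradicts Proposition 2.2(a) at a stage of the corresponding type. Hence $d=1$.

So $K_\infty$ is an algebraic closure of $K$. It embeds over $K$ in every other algebraic closure, and any such embedding is onto. This proves Theorem A. ∎

## 3. The model

For $x,y\in\mathbb Q^\omega$, write $x<_ny$ if $x(k)<y(k)$ for all $k\ge n$. Write $x<^*y$ if $x<_ny$ for some $n$. The notation $x\le^*y$ means "$x<^*y$ or $x=y$". *Incomparable* means that neither $x\le^*y$ nor $y\le^*x$. Inequalities between sets are understood elementwise.

We use two elementary facts about finite strict partial orders.

**(P1)** A strictly increasing map from a subset of a finite poset to $\mathbb Q$ extends to a strictly increasing map on the whole poset. (Add one point at a time.)

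**(P2)** Two partial orders that agree on the intersection of their domains are both induced by one partial order on the union. (Take the transitive closure.)

### 3.1. The forcing

Work over the constructible universe $L$. A condition $p$ consists of a finite set $D_p\subseteq\omega$, a strict partial order $<_p$ on $D_p$, a number $n_p$, and sequences $s^p_i\in\mathbb Q^{n_p}$ for $i\in D_p$. Put $q\le p$ if:

- $D_q\supseteq D_p$, and $<_q$ induces exactly $<_p$ on $D_p$;
- $n_q\ge n_p$, and $s^q_i\supseteq s^p_i$ for $i\in D_p$;
- $s^q_i(k)<s^q_j(k)$ whenever $i<_pj$ and $n_p\le k<n_q$.

Let $G$ be generic and put $M=L[G]$. By (P1), $G$ yields sequences $x_i\in\mathbb Q^\omega$ for $i\in\omega$. Put $A=\{x_i:i\in\omega\}$.

If $i\ne j$ are in $D_p$ and $i\not<_pj$, then (P1) lets us add a coordinate $k$ with $s_i(k)>s_j(k)$. By genericity the $x_i$ are distinct, and every $p\in G$ satisfies
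$$x_i{\restriction}n_p=s^p_i,\qquad i<_pj\iff x_i<^*x_j\iff x_i<_{n_p}x_j\qquad(i,j\in D_p).\tag{1}$$
Conversely, a condition $p$ satisfying (1) belongs to $G$: any $r\in G$ with $D_r\supseteq D_p$ and $n_r\ge n_p$ extends it.

Permutations of $\omega$ in $L$ act on the forcing. They permute the canonical names for the $x_i$ and fix the canonical name for $A$.

For finite $E\subseteq A$, let $\mathrm{OD}_E$ be the class of sets definable in $M$ from ordinals, the set $A$, and the elements of $E$. Let $N$ be the class of sets hereditarily in $\bigcup_E\mathrm{OD}_E$. We use these standard facts [10, Chapter 13].

- $N$ is a transitive model of ZF containing $A$.
- A subset of $N$ that belongs to some $\mathrm{OD}_E$ belongs to $N$.
- $\mathrm{OD}_E$ has a canonical well-order, uniformly definable in $M$ from $A$ and $E$. (List $E$ in lexicographic order.)

From now on we argue in $M$ unless stated otherwise.

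**Lemma 3.1 (extension).** Let $B\subseteq A$ be finite, let $s\in\mathbb Q^n$, and let $X,Y\subseteq B$ satisfy $X<_nY$. There is $c\in A\setminus B$ such that $c{\restriction}n=s$, $X<_nc<_nY$, and for all $b\in B$,
$$b<^*c\iff\exists x\in X\ (b\le^*x),\qquad c<^*b\iff\exists y\in Y\ (y\le^*b).$$

*Proof.* Take $p\in G$ with $n_p\ge n$ whose domain contains the indices of $B$. Given $q\le p$, add a new index. Put it above exactly the downward closure of the indices of $X$, and below exactly the upward closure of those of $Y$. This gives a partial order inducing $<_q$.

Give the new index a sequence of length $n_q$ that begins with $s$ and, at each coordinate in $[n,n_q)$, lies strictly between the values for $X$ and those for $Y$. This is possible below $n_p$ because $p\in G$, and from $n_p$ on because $q\le p$.

Conditions obtained in this way are dense below $p$. Apply (1) to one in $G$. ∎

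### 3.2. Cells

A *cell over $E$*, where $E\subseteq A$ is finite, is specified by:

- a finite set $I$ of variables, disjoint from $A$, and a number $n$;
- pairwise distinct sequences $s_i\in\mathbb Q^n$ for $i\in I$, all different from every $e{\restriction}n$ with $e\in E$;
- a strict partial order $\prec$ on $E\cup I$ whose restriction to $E$ agrees with both $<^*$ and $<_n$.

For $a\in A^I$, use the convention $a_e=e$ for $e\in E$. The cell is the set $O$ of all $a\in A^I$ such that $a_i{\restriction}n=s_i$ for $i\in I$ and
$$u\prec w\iff a_u<^*a_w\iff a_u<_na_w\qquad(u,w\in E\cup I).\tag{2}$$
It belongs to $\mathrm{OD}_E$. Its tuples are injective and avoid $E$. **Every cell is nonempty**, since Lemma 3.1 lets us choose the coordinates one at a time.

For $J\subseteq I$, let $O{\restriction}J$ be the cell obtained by discarding the other variables from the data.

**Lemma 3.2 (continuity).** Let $S\subseteq A^I$ belong to $\mathrm{OD}_E$, and let $a\in S$ be injective and avoid $E$. There is a cell $O$ over $E$ with $a\in O\subseteq S$.

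*Proof.* Let $D\subseteq\omega$ be the set of indices of $E\cup\operatorname{ran}a$. Express $a\in S$ by a formula $\phi$ with ordinal parameters, the name for $A$, and the names for $x_j$, $j\in D$. Take $p\in G$ forcing $\phi$, with $D\subseteq D_p$ and with the sequences $s^p_j$, $j\in D$, distinct.

We claim that $p{\restriction}D$ forces $\phi$. Let $q\le p{\restriction}D$. Take a finite permutation $\pi$ fixing $D$ pointwise with $\pi[D_p]\cap D_q=D$. Then $\pi p$ forces $\phi$. Use (P1) at each coordinate in $[n_p,n_q)$ to lengthen the sequences of $\pi p$, respecting its order and agreeing with $q$ on $D$. Amalgamate the two orders by (P2). The result extends both $q$ and $\pi p$, proving the claim.

The condition $p{\restriction}D$ specifies a cell $O$ over $E$ containing $a$. Given $b\in O$, take a finite permutation $\sigma$ that fixes the indices of $E$ and sends the index of each $a_i$ to that of $b_i$. The condition $\sigma(p{\restriction}D)$ satisfies (1), so it belongs to $G$. It forces the formula expressing $b\in S$. ∎

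## 4. Duplication

Fix a field $k$. Let $k[A^I]$ be the space of finite formal linear combinations of tuples in $A^I$. Forgetting coordinate $i$ gives a linear map
$$\partial_i:k[A^I]\to k[A^{I\setminus\{i\}}].$$
A *cycle in* a cell $O$ is an element $z\in k[O]$ with $\partial_iz=0$ for all $i\in I$.

A *cube in* $O$ consists of incomparable points $a_i^0,a_i^1$ for each $i\in I$, such that every tuple $a^\varepsilon=(a_i^{\varepsilon_i})_{i\in I}$, $\varepsilon\in2^I$, belongs to $O$. Its *alternating sum* is $\sum_\varepsilon(-1)^{|\varepsilon|}a^\varepsilon$, where $|\varepsilon|=\sum_i\varepsilon_i$.

We will use the following observation twice.

**Doubling.** If $J\subseteq I$ and $(a_j^0,a_j^1)_{j\in J}$ is a cube in $O{\restriction}J$, then
$$\{w\in A^{I\setminus J}:(a^\varepsilon,w)\in O\text{ for all }\varepsilon\in2^J\}$$
is a cell over $E\cup\{a_j^0,a_j^1:j\in J\}$.

Its order is obtained from $\prec$ by replacing each $j\in J$ with two incomparable copies. The requirement on parameters holds because any two parameters either form a pair $a_j^0,a_j^1$ or occur together in some $E\cup\operatorname{ran}a^\varepsilon$.

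**Lemma 4.1.** Every cycle in a cell $O$ is a linear combination of alternating sums of cubes in $O$.

*Proof.* We use induction on $|I|$, for all parameter sets at once. For $I=\varnothing$, the empty tuple is the alternating sum of the empty cube.

Suppose $I\ne\varnothing$, and let $z$ be a cycle. Let $\mathcal C$ be the span of the alternating sums of cubes in $O$. The *points* of $z$ are the elements of $E$ and the entries of tuples in its support. Label them by $\ell(e)=e$ and $\ell(a_i)=i$. The prescribed initial segments make this unambiguous.

For $i\in I$, collect terms according to coordinate $i$:
$$z=\sum_{\ell(b)=i}b\otimes z_b.$$
The cycle equations say that $\partial_jz_b=0$ for $j\ne i$, and that $\sum_bz_b=0$.

Let $b$ be a point with label $i$. Suppose $b'$ is incomparable with $b$, and $(b',w)\in O$ for every $w$ in the support of $z_b$. Then $z_b$ is a cycle in the cell obtained by doubling $i$ to $b,b'$. The induction hypothesis gives
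$$(b-b')\otimes z_b\in\mathcal C.\tag{3}$$
In particular, if $b'$ is not already a point of $z$, replacing $b$ by $b'$ throughout $z$ gives a cycle in $O$ congruent to $z$ modulo $\mathcal C$.

*Step 1: remove comparabilities not prescribed by the labels.* We replace each point outside $E$ once. Call a point *settled* if it is in $E$ or is one of the replacements. We maintain the following condition on the current points:
$$u<^*w\text{ and }w\text{ settled}\quad\Longrightarrow\quad\ell(u)\prec\ell(w).\tag{4}$$
It holds initially by (2).

Take an unsettled point $b$ whose label $i$ is $\prec$-minimal among labels of unsettled points. Consider the points that lie in $E$ or share a tuple of the support with $b$. Let $X$ consist of those with label below $i$, and $Y$ of those with label above $i$. Then $X<_nb<_nY$, and every point of $X$ is settled.

Apply Lemma 3.1 to the set of current points, with $X$, $Y$ and $s_i$, obtaining $b'$. For every current point $u$,
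$$u<^*b'\Rightarrow u<^*b,\qquad b'<^*u\Rightarrow b<^*u.$$
So $b'$ is incomparable with $b$ and with every point incomparable with $b$. Also $X<_nb'<_nY$. Thus replacing $b$ by $b'$ keeps every tuple in $O$, and (3) applies.

Condition (4) is preserved. If $u<^*b'$, then $u\le^*w$ for some settled $w\in X$, so $\ell(u)\preceq\ell(w)\prec i$. If $b'<^*w$ with $w$ settled, then $b<^*w$, so $i\prec\ell(w)$.

After finitely many replacements, we may therefore assume that $u<^*w$ implies $\ell(u)\prec\ell(w)$ for all points of $z$.

*Step 2: replace all points of one label by a single point.* Let $i$ be $\prec$-maximal in $I$. Among the points of $z$, put
$$X=\{u:\ell(u)\prec i\},\qquad Y=\{u:i\prec\ell(u)\}.$$
By Step 1, $X$ is downward closed and $Y$ is upward closed among these points. By maximality $Y\subseteq E$, so (2) gives $X<_nY$.

Lemma 3.1 gives a new point $c$ extending $s_i$, with $X<_nc<_nY$, that is incomparable with all other points of $z$. Hence (3) applies with $b'=c$ for every $b$ of label $i$. Since $\sum_bz_b=0$,
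$$z=\sum_{\ell(b)=i}(b-c)\otimes z_b\in\mathcal C.\qquad∎$$

Now suppose that $k\in N$ and that $V\in N$ is a vector space over $k$. Suppose also that both structures, and every element of $k$, belong to $\mathrm{OD}_E$. The letters $F,F'$ will range over finite subsets of $A$ containing $E$. Put $V_F=V\cap\mathrm{OD}_F$. These are subspaces whose union is $V$.

**Lemma 4.2 (duplication).** Let $a\in A^I$ enumerate $F\setminus E\ne\varnothing$ without repetition. Suppose
$$x\in V_F\cap\sum_{F'\not\supseteq F}V_{F'}.$$
There are a cell $O\ni a$ over $E$ and an $\mathrm{OD}_E$ function $f:O\to V$ such that $f(a)=x$ and the linear extension of $f$ vanishes on every cycle in $O$.

*Proof.* Write $x$ as a finite sum of vectors in spaces $V_{F'}$, each $F'$ omitting some $a_i$. Let $c\in A^J$ enumerate without repetition the elements of these sets $F'$ outside $F$, where $J\cap I=\varnothing$.

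A vector definable from a tuple and $\mathrm{OD}_E$ parameters is the value at that tuple of an $\mathrm{OD}_E$ function into $V$: use the same definition at other tuples, with value $0$ when it does not define a vector. Grouping the summands by an omitted coordinate, we obtain $\mathrm{OD}_E$ functions $f$ and $g_i$ with $f(a)=x$ and
$$f(a)=\sum_{i\in I}g_i\big(a{\restriction}(I\setminus\{i\}),c\big).\tag{5}$$
By Lemma 3.2, this identity holds throughout a cell $\tilde O\ni(a,c)$ over $E$. Put $O=\tilde O{\restriction}I$.

Take any cube in $O$. By doubling and the nonemptiness of cells, there is a single tuple $c'$ with $(a^\varepsilon,c')\in\tilde O$ for all $\varepsilon$. Take the alternating sum of (5) over these tuples. The $i$-th term on the right does not depend on $\varepsilon_i$, so it cancels. Hence
$$\sum_\varepsilon(-1)^{|\varepsilon|}f(a^\varepsilon)=0.$$
Lemma 4.1 completes the proof. ∎

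## 5. Linear algebra in $N$

**Proposition 5.1.** Under the assumptions preceding Lemma 4.2:

(a) In $N$, the space $V$ embeds in a space with a basis that injects into $[A]^{<\omega}\times\theta$ for some ordinal $\theta$.

(b) For every nonzero $v\in V_E$, there is a linear functional $\varphi\in N\cap\mathrm{OD}_E$ on $V$ with $\varphi(v)=1$.

*Proof.* Let $\mathcal T$ be the set of all pairs $t=(O,f)$ such that $O$ is a cell over $E$ with variable set $I_t=\{0,\dots,m-1\}$ for some $m\ge1$, and $f:O\to V$ is an $\mathrm{OD}_E$ function vanishing on cycles. Then $\mathcal T\in N\cap\mathrm{OD}_E$.

Adjoin to $V$ free generators $[t,i,w]$, for $t\in\mathcal T$, $i\in I_t$ and $w\in A^{I_t\setminus\{i\}}$. Let $V^+$ be the quotient by the span of the relators
$$f(a)-\sum_{i\in I_t}\big[t,i,a{\restriction}(I_t\setminus\{i\})\big]\qquad(t=(O,f)\in\mathcal T,\ a\in O).\tag{6}$$

The map $V\to V^+$ is injective. Indeed, a linear combination of relators is specified by elements $z_t\in k[O]$ for finitely many $t=(O,f)$. If the combination lies in $V$, its coefficients on the new generators vanish. This says that $\partial_iz_t=0$ for all $t$ and $i$. Then every $f(z_t)$ is zero, so the combination is zero.

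Put $V^0=V$ and $V^{r+1}=(V^r)^+$, and let $W$ be the direct limit. The whole sequence and its embeddings are $\mathrm{OD}_E$, with all terms in $N$. So they and $W$ belong to $N\cap\mathrm{OD}_E$. An $\mathrm{OD}_E$ injection preserves and reflects membership in $\mathrm{OD}_F$, so we may regard each $V^r$ as a subspace of $W$.

Write $W_F^-=\sum_{F'\subsetneq F}W_{F'}$. We claim that
$$W_F\cap\sum_{F'\not\supseteq F}W_{F'}\subseteq W_F^-.\tag{7}$$
For $F=E$ both sums are empty. Otherwise, take $x$ in the left side. The vector $x$ and finitely many summands witnessing this lie in one $V^r$. Apply Lemma 4.2 there, obtaining $t=(O,f)$ with $f(a)=x$. In $V^{r+1}$, relation (6) expresses $x$ as the sum of the vectors $[t,i,a{\restriction}(I_t\setminus\{i\})]$. Since $t\in\mathrm{OD}_E$, the $i$-th of these belongs to $W_{F\setminus\{a_i\}}$. This proves (7).

Well-order each $W_F$ canonically. Let $B_F$ consist of the vectors of $W_F$ that are not in the span of $W_F^-$ and their predecessors. It is a basis of $W_F$ modulo $W_F^-$.

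By induction on $|F|$, the sets $B_F$ together span $W$. They are also pairwise disjoint and jointly independent. For, in a nontrivial relation among them, take an inclusion-maximal $F$ that contributes. By (7) its contribution lies in $W_F^-$, contrary to the definition of $B_F$.

The assignment of the well-ordered set $B_F$ to $F$ is $\mathrm{OD}_E$ and belongs to $N$. This proves (a).

For (b), note that $W_E^-=0$, so $v$ lies in the span of $B_E$. The coordinate functional of some element of $B_E$ is therefore nonzero on $v$. This functional is $\mathrm{OD}_E$. Rescale it and restrict it to $V$. ∎

**Proof of Theorem B(1).** Choose $E$ so that the space, the field and a well-order of the field are $\mathrm{OD}_E$. Then every scalar is $\mathrm{OD}_E$, and Proposition 5.1(a) applies. ∎

**Proof of Theorem B(2).** Let $(V_i,v_i)_{i\in I}\in N$ be an instance of LF, belonging to $\mathrm{OD}_E$. For each prime $p$, form
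$$U_p=\Big(\mathbb F_pu_p\oplus\bigoplus_{p_i=p}V_i\Big)\Big/\operatorname{span}\{v_i-u_p:p_i=p\}.$$
The image of $u_p$ is nonzero, since the $v_i$ are independent in the direct sum. Both this vector and $U_p$ are $\mathrm{OD}_E$. By Proposition 5.1(b), some $\mathrm{OD}_E$ functional on $U_p$ sends it to $1$. Take the canonically least one.

The resulting sequence of functionals is $\mathrm{OD}_E$, so it belongs to $N$. Composing with the maps $V_i\to U_{p_i}$ proves LF in $N$. Theorem A gives UAC. ∎

## 6. What fails in $N$

The remaining assertions come from one configuration.

**Lemma 6.1.** Let $R\in N$ be a binary relation on $A$ that contains $(a,b)$ or $(b,a)$ whenever $a\ne b$. There are pairs $(a_t,b_t)\in R$, for $t=1,2,3$, with $a_t\ne b_t$ and with $b_t<^*a_u$ whenever $t\ne u$.

*Proof.* Suppose $R\in\mathrm{OD}_E$. By Lemma 3.1, take $a,b$ incomparable with each other and with every element of $E$. We may assume $(a,b)\in R$. Lemma 3.2 gives a cell $O$ over $E$ with $(a,b)\in O\subseteq R$. Let $n$ be the length of its initial segments.

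Use Lemma 3.1 to choose $b_1,b_2,b_3$ extending $b{\restriction}n$, incomparable with each other and with $E$. For each $t$, apply it again with
$$B=E\cup\{b_1,b_2,b_3\},\qquad X=\{b_u:u\ne t\},\qquad Y=\varnothing,\qquad s=a{\restriction}n,$$
obtaining $a_t$. Then $a_t$ is incomparable with $b_t$ and with $E$, so $(a_t,b_t)\in O$. ∎

**Proof of Theorem B(3).** Suppose $\mu$ is such a measure in $N$. Apply Lemma 6.1 to
$$R=\{(a,b):\mu\{k:a(k)\le b(k)\}\ge1/2\}.$$
The three sets $Z_t=\{k:a_t(k)\le b_t(k)\}$ each have measure at least $1/2$. For $t\ne u$, any sufficiently large $k\in Z_t\cap Z_u$ would satisfy
$$a_t(k)\le b_t(k)<a_u(k)\le b_u(k)<a_t(k).$$
So the pairwise intersections are finite, and the union has measure at least $3/2$. This is impossible. ∎

**Proof of Theorem B(4).** The last step is a standard argument; compare Blass [3]. Work in $N$. By Theorem B(3), every ultrafilter on $\omega$ is principal. Consequently every ultrafilter is closed under intersections of $\omega$-sequences. Otherwise, mapping a point to the first set in the sequence that omits it would give a nonprincipal ultrafilter on $\omega$.

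Let $X$ be any set. Apply Proposition 5.1(a) to the $\mathbb F_2$-space with basis $X$. It follows that $X$ injects into the set of finite subsets of $[A]^{<\omega}\times\theta$. Listing finite sets in lexicographic order, we obtain an injection of $X$ into $2^\omega\times\lambda$ for some ordinal $\lambda$.

A nonprincipal ultrafilter on $X$ would thus give one on $2^\omega\times\lambda$. Its projection to $2^\omega$ is principal, by deciding each bit and intersecting. So its projection $U$ to $\lambda$ is nonprincipal and countably complete. Then $L[U]$ has a measurable cardinal, and $0^\#$ exists in $M$. This is impossible in a set-generic extension of $L$ [10, Chapter 18]. ∎

**Proof of Theorem B(5).** Take propositional variables $P_{ab}$ for distinct $a,b\in A$. Consider all clauses
$$P_{ab}\vee P_{ba},$$
together with the clauses
$$\neg P_{ab}\vee\neg P_{a'b'}\qquad\text{whenever }b<^*a'\text{ and }b'<^*a.$$
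Any linear extension of $<^*$ satisfies these clauses when $P_{ab}$ is read as "$a$ precedes $b$". Finite posets have linear extensions, so every finite set of clauses is satisfiable.

By Lemma 6.1, no assignment in $N$ satisfies all the clauses. In particular, $(A,<^*)$ has no linear extension in $N$. ∎

**Proof of Corollary C.** The construction gives relative consistency in the usual way. BPI implies the existence of a nonprincipal ultrafilter on $\omega$. The Hahn–Banach theorem, applied to $\limsup$ on $\ell^\infty$, gives a measure of the kind excluded by Theorem B(3). The first assertion now follows from Theorem B.

For the second, consider a finitely solvable system of linear equations over $\mathbb F_p$. Form the free vector space on its variables and one further vector $v$. Quotient by $\sum_xc_xx-bv$ for each equation $\sum_xc_xx=b$. Finite solvability shows that $v$ remains nonzero. By LF there is a functional sending $v$ to $1$, and its values on the variables solve the system. So compactness for linear equations over every $\mathbb F_p$ holds in $N$, while compactness for 2SAT fails. ∎

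It would be interesting to know whether UAC and the nonexistence of nonprincipal ultrafilters on $\omega$ are jointly consistent with DC, for instance in a balanced extension of the Solovay model in the sense of [19].

## References

1. B. Banaschewski, *Algebraic closure without choice*, Z. Math. Logik Grundlag. Math. 38 (1992), 383–385.
2. A. Banerjee and A. Gopaulsingh, *On Erdős–Dushnik–Miller theorem without AC*, arXiv:2211.05665.
3. A. Blass, *A model without ultrafilters*, Bull. Acad. Polon. Sci. 25 (1977), 329–331.
4. A. Ghosh, P. Hofman and S. Lasota, *Solvability of orbit-finite systems of linear equations*, LICS 2022.
5. J. E. Graver and W. B. Jurkat, *The module structure of integral designs*, J. Combin. Theory Ser. A 15 (1973), 75–90.
6. J. D. Halpern and A. Lévy, *The Boolean prime ideal theorem does not imply the axiom of choice*, Proc. Sympos. Pure Math. 13, Part I, AMS, 1971.
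7. S. H. Hechler, *On the existence of certain cofinal subsets of ${}^\omega\omega$*, Proc. Sympos. Pure Math. 13, Part II, AMS, 1974.
8. W. Hodges, *Läuchli's algebraic closure of Q*, Math. Proc. Cambridge Philos. Soc. 79 (1976), 289–297.
9. P. Howard and J. E. Rubin, *Consequences of the Axiom of Choice*, AMS, 1998.
10. T. Jech, *Set Theory*, third edition, Springer, 2003.
11. T. Kátay, L. M. Tóth and Z. Vidnyánszky, *The CSP dichotomy, the axiom of choice, and cyclic polymorphisms*, arXiv preprint, 2023.
12. H. Läuchli, *Auswahlaxiom in der Algebra*, Comment. Math. Helv. 37 (1962), 1–18.
13. S. Lang, *Algebra*, revised third edition, Springer, 2002.
14. A. Li, I. Shah, M. Snodgrass, R. Thornton and R. Zhou, *Compactness principles for CSPs and the Axiom of Choice*, arXiv:2609.33873.
15. A. R. D. Mathias, *The order extension principle*, Proc. Sympos. Pure Math. 13, Part II, AMS, 1974.
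16. M. Morillon, *Linear forms and axioms of choice*, Comment. Math. Univ. Carolin. 50 (2009).
17. *Is the statement that every field has an algebraic closure known to be equivalent to the ultrafilter lemma?*, MathOverflow, 2010.
18. R. Nagpal, *FI-modules and the cohomology of modular representations of symmetric groups*, Ph.D. thesis, University of Wisconsin–Madison, 2015.
19. P. Larson and J. Zapletal, *Geometric Set Theory*, AMS, 2020.
20. J. Zapletal, *Noetherian spaces in choiceless set theory*, arXiv preprint, 2021.
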